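\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\oP}{\overline{\mathbb P}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Wh}{Wh}

\title{Gordon's contractible manifolds and classical knot invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

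\begin{document}

\begin{abstract}
Gompf's cork, like many others, is obtained by extending $1/m$-surgery on a slice knot across a slice disk. We show that for large $m$, such surgeries turn classical invariants into smooth obstructions. If the Levine--Tristram signature of a knot is negative somewhere, then its $1/m$-surgery bounds no smooth negative-definite $4$-manifold once $m$ is large. Moreover, the surgeries on every knot of infinite algebraic concordance order generate a subgroup of infinite rank in the homology cobordism group. We also give a condition on characters of the branched double cover under which two ribbon disks yield exotic contractible manifolds and corks. The proofs count instantons of energy $O(1/m)$ on an orbifold and require no computation of Floer homology.
\end{abstract}

\maketitle

\section{Introduction}

A basic problem in four-dimensional topology is to decide which homology spheres bound contractible manifolds, and in how many ways. Freedman showed that topologically there is always exactly one such filling \cite{Fre}. In the smooth category both existence and uniqueness fail. The failure of uniqueness was discovered by Akbulut \cite{Akb} and is recorded by \emph{corks}: pairs $(C,f)$ in which $C$ is compact and contractible and $f$ is a diffeomorphism of $\partial C$ with no smooth extension to $C$.

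A large supply of examples comes from a construction of Gordon \cite{Gor}. A slice disk $D$ for a knot $K$ determines, for each $m\neq0$, a contractible manifold $C_{D,m}$ with boundary $S^3_{1/m}(K)$. Gompf's infinite-order corks \cite{Gom} have this form. Dai--Mallick--Zemke \cite{DMZ} gave a condition on knot Floer homology under which a diffeomorphism of $(S^3,K)$ extends over no homology ball bounded by $S^3_{1/m}(K)$. Two questions lie behind this line of work.

\begin{question}\label{q:main}
\leavevmode
\begin{enumerate}
\item For which knots $K$ does $S^3_{1/m}(K)$ bound a smooth homology ball, or at least a smooth negative-definite manifold?
\item If $K$ is slice, what does the smooth manifold $C_{D,m}$ remember about $D$?
\end{enumerate}
\end{question}

The first question was posed for definite fillings and all slopes by Owens--Strle \cite{OS}. Furuta \cite{Fur} proved that the positive $1/m$-surgeries on a positive torus knot are linearly independent in the homology cobordism group. Nozaki--Sato--Taniguchi \cite{NST} extended this to knots for which the Fr\o yshov invariant $h(S^3_1(K))$ is negative. By Baldwin--Sivek \cite{BS} and Daemi--Imori--Sato--Scaduto--Taniguchi \cite{DISST}, this covers non-slice quasipositive knots and alternating knots of negative signature. The result closest to ours is \cite[Theorems 6.15 and 6.16]{DISST}, where the hypotheses are that $\sigma(K)\le0$ and that the filtered instanton invariant $\Gamma_K(-\sigma(K)/2)$ exceeds $1/8$. For the second question, criteria using Heegaard Floer homology appear in \cite{DHM,DMZ}. Dai--Mallick--Taniguchi \cite{DMT} recently gave one using filtered singular instanton homology, and verified it in an example by studying traceless representations.

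Each of these criteria needs Floer-theoretic information about $K$. This is to be expected, since topologically there is nothing to obstruct. In this paper we show that once $m$ is large, classical information is enough. In particular, the Seifert matrix alone can obstruct the existence of a smooth filling.

\subsection{Statement of results}
Let $K$ be a knot in an oriented integer homology sphere $Y$. We regard its Levine--Tristram signature $\sigma_K$ as a function on the unit circle with the roots of the Alexander polynomial removed. The right-handed trefoil has $\sigma_K(-1)=-2$. We call a $4$-manifold \emph{negative-definite} if $b^+=0$, with no condition on its first homology. All $4$-manifolds below are smooth and oriented.

\begin{theorem}\label{thm:definite}
If $\sigma_K$ takes a negative value, then there is an $m_0$ such that $Y_{1/m}(K)$ bounds no negative-definite $4$-manifold for any $m\ge m_0$.
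\end{theorem}

Write $\Theta^3_\Q$ for the rational homology cobordism group. Linear independence in $\Theta^3_\Q$ implies linear independence in $\Theta^3_\Z$.

\begin{theorem}\label{thm:independent}
If $\sigma_K$ is not identically zero, then the homology spheres $Y_{1/m}(K)$, $m\in\Z$, generate a subgroup of infinite rank in $\Theta^3_\Q$. If $Y=S^3$ and $\sigma_K$ takes a negative value, then for some $m_0$ the whole family
\[
\{S^3_{1/m}(K)\}_{m\ge m_0}
\]
is linearly independent in $\Theta^3_\Q$.
\end{theorem}

The function $\sigma_K$ vanishes exactly when $K$ has finite order in the algebraic concordance group \cite{Lev}. Thus Theorem~\ref{thm:independent} applies to every knot of infinite algebraic order. This includes knots whose surgeries all have the same $d$-invariants as those of the unknot; see Section~\ref{sec:examples}. We also obtain a partial converse to Gordon's construction:

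\begin{corollary}\label{cor:converse}
Let $K$ be a knot in $S^3$.
\begin{enumerate}
\item If $S^3_{1/m}(K)$ bounds a rational homology ball for infinitely many positive $m$ and infinitely many negative $m$, then $K$ has finite algebraic concordance order.
\item If $S^3_r(K)$ bounds a negative-definite manifold for arbitrarily small rational $r>0$, then $\sigma_K\ge0$.
\end{enumerate}
\end{corollary}

There is a consequence for topologically slice knots as well. Let $\Wh_j(K)$ be the untwisted double of $K$ whose clasp has $j$ full twists, so that $\Wh_1(K)$ is the positive Whitehead double. These knots have Alexander polynomial one.

\begin{corollary}\label{cor:doubles}
If $K\subset S^3$ and $\sigma_K$ takes a negative value, then for some $j_0$ the knots $\{\Wh_j(K)\}_{j\ge j_0}$ are linearly independent in the smooth concordance group.
\end{corollary}

We turn to the second part of Question~\ref{q:main}. Let $\mu$ be a meridian of $K\subset S^3$ and let $X_D$ be the exterior of a slice disk $D$. A representation $\rho\colon\pi_1(S^3\setminus K)\to SU(2)$ is \emph{traceless} if $\operatorname{tr}\rho(\mu)=0$. It is then \emph{nondegenerate} if $H^1(\pi_1(S^3\setminus K)/\langle\!\langle\mu^4\rangle\!\rangle;\ad\rho)=0$.

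\begin{theorem}\label{thm:disks}
Let $D$ be a ribbon disk and $D'$ any slice disk for $K$. Suppose that some irreducible, nondegenerate, traceless representation extends over $X_D$ but not over $X_{D'}$. Then for all sufficiently large $|m|$ of one sign, the manifolds $C_{D,m}$ and $C_{D',m}$ are homeomorphic but not diffeomorphic relative to the boundary.
\end{theorem}

For dihedral representations, the hypothesis can be read from the branched double covers $\Sigma(K)$ and $\Sigma(D)$.

\begin{corollary}\label{cor:cork}
Let $D$ and $D'$ be ribbon disks for $K$. Suppose that a character $\chi\colon H_1(\Sigma(K))\to U(1)$ with $H^1(\Sigma(K);\C_\chi)=0$ extends over $\Sigma(D)$ but not over $\Sigma(D')$. Then the conclusion of Theorem~\ref{thm:disks} holds. If in addition $D'=\phi(D)$ for an orientation-preserving diffeomorphism $\phi$ of $B^4$ preserving $K$, then for the same $m$ the diffeomorphism of $S^3_{1/m}(K)$ induced by $\phi$ makes $C_{D,m}$ a cork.
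\end{corollary}

\begin{remark}
The thresholds above depend on the knot, and we make no claim for small $m$. Unlike \cite{DMZ,DMT}, Corollary~\ref{cor:cork} concerns a specific filling and does not assert that the cork is strong. We also do not settle Gompf's question \cite[Question 1.6]{Gom} of which knots make the swallow-follow twist a $\Z$-cork; see Remark~\ref{rem:gompf}.
\end{remark}

Our method descends from that of Fintushel--Stern \cite{FS} and Furuta \cite{Fur}; see also \cite{HK}. We attach to a filling of $Y_{1/m}(K)$ an orbifold cobordism ending at $(Y,K)$. This carries a reducible instanton of energy $O(1/m)$ whose index is governed by $\sigma_K$. The appearance of $\sigma_K$ in such indices is familiar from \cite{Ech,Imo}, and for $m=1$ with traceless holonomy the cobordism is the one used in \cite{DISST}. What is new is that we let the energy tend to zero while keeping the end $(Y,K)$ fixed, so that the Floer homology of $K$ plays no role. The cost is an orbifold point of large order, where very small bubbles could form. We exclude these by an arithmetic choice of $m$.

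\subsection*{Organization}
Section~\ref{sec:background} collects background and constructs the orbifold cobordism. Section~\ref{sec:obstruction} establishes the general obstruction and Theorem~\ref{thm:definite}. Theorems~\ref{thm:independent} and \ref{thm:disks} are proved in Sections~\ref{sec:independent} and \ref{sec:disks}. Section~\ref{sec:examples} contains the proofs of the corollaries and some examples.

\section{Background}\label{sec:background}

\subsection{Gordon's construction}
Given a slice disk $D$ for $K$, the manifold $C_{D,m}$ is obtained from $X_D$ by attaching a $2$-handle along a meridian of $K$ with framing $-m$. It is contractible, and its boundary is $S^3_{1/m}(K)$. Reversing orientation gives $-C_{D,m}=C_{-D,-m}$.

For a fixed knot $K\subset Y$ we abbreviate $Y_{1/m}(K)$ to $Y_m$, so that $Y_0=Y$. The following cobordisms are also used in \cite{NST}.

\begin{lemma}\label{lem:B}
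For each $m$ there is a negative-definite cobordism $B_m$ from $Y_m$ to $Y_{m-1}$ with $H_1(B_m)=0$. If $Y=S^3$, it is simply connected.
\end{lemma}
\begin{proof}
Attach a $(-1)$-framed $2$-handle to $Y_m\times I$ along a Seifert longitude $\lambda$ of $K$. The intersection form is $(-1)$. The surgery twists the boundary torus of the knot exterior along $\lambda$, which changes the filling slope from $\mu+m\lambda$ to $\mu+(m-1)\lambda$. The fundamental group is the knot group modulo $\mu$ and $\lambda$.
\end{proof}

\subsection{Signatures}\label{sec:signatures}
The function $\sigma_K$ is locally constant, even-valued, and invariant under complex conjugation. Let $\omega\neq1$ be a $b$th root of unity in its domain. Then the $\omega$-eigenspace of the first homology of the $b$-fold branched cover of $K$ vanishes.

Let $X_0$ be a simply connected manifold bounded by $Y$, and push a genus $g$ Seifert surface $F$ into $X_0$. The $\omega$-eigenspace of the homology of the $b$-fold cover branched along $F$ is concentrated in degree two. Its intersection form is the sum of the form of $X_0$ and a nondegenerate form of rank $2g$ and signature $\sigma_K(\omega)$; see \cite{Vir}.

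\subsection{Instantons on orbifolds}
Metrics, bundles and connections on an orbifold are required to be invariant in its local charts. We attach cylindrical ends to boundary components without changing notation. An \emph{instanton} is an anti-self-dual $SU(2)$-connection. Its energy is normalized to equal $c_2$ on a closed manifold. A flat connection $\beta$ on a closed $3$-orbifold is \emph{nondegenerate} if $H^1(\ad\beta)=0$.

We use the standard Fredholm, transversality, excision and gluing theory of \cite{DK,Don02}. It applies to orbifolds by working equivariantly in charts, as in \cite{FS,KM,DS}. We record three facts.

\begin{enumerate}
\item[(G1)] \emph{Uniform decay} \cite[Chapter 4]{Don02}. Let $\beta$ be a nondegenerate flat connection on a closed Riemannian $3$-orbifold $N$. There is a $\delta(\beta)>0$ with the following property. Every instanton on $[0,\infty)\times N$ which is asymptotic to $\beta$ and has energy less than $\delta(\beta)$ can be put in a gauge on $[1,\infty)\times N$ where it converges to $\beta$ exponentially, with all derivatives and with uniform constants. For the trivial connection on a homology sphere $P$ we write $\delta(P)$.

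\item[(G2)] \emph{Uhlenbeck compactness} \cite[Section 4.4]{DK}. A sequence of instantons of bounded energy has a subsequence converging up to gauge on compact sets away from finitely many points. The limit extends over these points, possibly on a different bundle. The energy lost at a point with isotropy group $\Gamma$ is a positive integer multiple of $1/|\Gamma|$.

\item[(G3)] \emph{Additivity of the index} \cite[Chapter 3]{Don02}. Let $\Lambda$ be a Hermitian line bundle with connection over $X$, flat on the ends, with $H^1(\partial X;\Lambda)=0$. Write $\ind(X)$ for the complex index $-h^0+h^1-h^2$ of
\[
\Omega^0(\Lambda)\xrightarrow{\ d\ }\Omega^1(\Lambda)\xrightarrow{\ d^+\ }\Omega^+(\Lambda),
\]
or of the associated elliptic operator. Here forms decay exponentially, except that $0$-forms may tend to parallel sections. Gluing along a common end $N$ gives $\ind(X_1\cup X_2)=\ind(X_1)+\ind(X_2)+\dim H^0(N;\Lambda)$. If $X$ is a connected manifold and $\Lambda$ is flat and is trivial on the ends, then $\ind(X)=-1+b_1(X)-b^+(X)$.
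\end{enumerate}

\subsection{The orbifold trace}\label{sec:trace}
Fix integers $b\geq2$ and $m\ge1$, and let $\PP$ be the weighted projective plane $\PP(1,b,bm)$, regarded as an orbifold. Its orbifold locus is the sphere $S=\{z_0=0\}$. The isotropy group is $\Z/b$ everywhere on $S$ except at $p=[0:0:1]$. There it is $\Gamma=\Z/bm$, acting on $\C^2$ with weights $(1,b)$. The underlying space of $\PP$ is $\PP(1,1,m)$, in which $S\cdot S=1/m$.

A regular neighborhood of $S$ is the union of an orbifold ball about $q=[0:1:0]$ and an orbifold $2$-handle $H=(D^2\times D^2)/\Gamma$ about $p$. The handle is attached along an unknot with isotropy $\Z/b$. The complement of this neighborhood is a smooth $4$-ball.

Let $\cY$ be the orbifold with underlying space $Y$ and isotropy $\Z/b$ along $K$. Attach $H$ to $\cY\times I$ along $K\times\{1\}$ by the same attaching map, using Seifert framings to identify the neighborhoods of $K$ and the unknot. The new boundary is a Dehn surgery on $K$. Its slope is the rational self-intersection of the core of $H$ capped with a Seifert surface, which is $1/m$. Let $V$ be this cobordism with its orientation reversed. Then $V$ is negative-definite and
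\[
\partial V=\cY\sqcup-Y_m.
\]
Its orbifold locus is a disk $\Delta$ which bounds $K$ and contains $p$.

Let $\cL$ be the orbifold line bundle associated to the divisor $\Delta$. It agrees with $\cO(1)$ on $H$ and is trivialized away from $\Delta$. On $\cY$ it carries a flat connection with meridional holonomy $e^{\pm2\pi i/b}$. Put $x=c_1(\cL)$. The underlying space $|V|$ is homotopy equivalent to $Y\cup_KD^2$, and we have
\begin{equation}\label{eq:x}
x^2=-\frac1{b^2m},\qquad H^2(|V|;\Z)=\Z\cdot(bm\,x).
\end{equation}

\section{The General Obstruction}\label{sec:obstruction}

Throughout this section, suppose that $\sigma_K$ takes a negative value. The numbers $e^{4\pi ic/b}$ with $b$ prime and $0<c<b/4$ are dense in the upper half-circle. We can therefore fix such a pair $(b,c)$ so that $\omega=e^{4\pi ic/b}$ lies in the domain of $\sigma_K$ and
\[
n=-\tfrac12\sigma_K(\omega)\ge1.
\]
Fix a metric on $\cY$, and let $\theta$ be the flat connection on $\cL^c\oplus\cL^{-c}$ over $\cY$. It has stabilizer $U(1)$ and is nondegenerate by Section~\ref{sec:signatures}. Note that $\cY$, $\theta$ and $\delta(\theta)$ do not depend on $m$. We call $m>0$ \emph{good} if
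\[
((2c^2)!)^2\text{ divides }m\qquad\text{and}\qquad \kappa_m:=\frac{c^2}{b^2m}<\delta(\theta).
\]
There are infinitely many good $m$.

Let $W$ be a compact, connected, negative-definite manifold with $b_1(W)=0$ and
\[
\partial W=Y_m\sqcup P_1\sqcup\dots\sqcup P_k,
\]
where $k\ge0$ and the $P_i$ are integer homology spheres. Put $Z=W\cup_{Y_m}V$, and choose a cylindrical-end metric inducing the fixed metric on $\cY$. Extend $\cL$ trivially over $W$. Let $A_0$ be a split connection on $E=\cL^c\oplus\cL^{-c}$ which equals $\theta$ on the end $\cY$ and is the product connection on $W$ and on the ends $P_i$.

Consider the connections differing from $A_0$ by an element of a Sobolev space with small exponential weight. Let $\cG$ be the group of gauge transformations that tend to the identity on the end $\cY$ and to arbitrary constants on the ends $P_i$. This group acts freely, and the quotient is a connected Hilbert manifold $\cB$. The set $\cM\subset\cB$ of instantons is the zero set of the Fredholm section $F^+$. By \eqref{eq:x}, each of these instantons has energy $\kappa_m$.

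\begin{theorem}\label{thm:general}
If $m$ is good, then some instanton in $\cM$ has energy at least $\delta(P_i)$ on some end $P_i$. In particular, $k\ge1$.
\end{theorem}

The first theorem of the introduction is the case $k=0$.

\begin{proof}[Proof of Theorem~\ref{thm:definite}]
Let $m_0$ be good, and suppose that $Y_m$ bounds a negative-definite manifold for some $m\ge m_0$. Surgery on loops makes $b_1$ zero and does not change $b^+$. Attaching $B_m,\dots,B_{m_0+1}$ then gives a filling of $Y_{m_0}$ which contradicts Theorem~\ref{thm:general}.
\end{proof}

To prove Theorem~\ref{thm:general}, we show that if it failed, then $\cM$ would be a compact space with a circle action whose fixed points cannot cancel.

\subsection{Compactness}
Uhlenbeck's theorem allows a bubble at $p$ of energy $1/bm$, and this may be smaller than $\kappa_m$. The divisibility condition on $m$ is there to exclude such bubbles.

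\begin{lemma}\label{lem:bubble}
If $m$ is good, then no sequence in $\cM$ loses energy at a point.
\end{lemma}
\begin{proof}
Since $m>c^2$, we have $\kappa_m<1/b$. By (G2), energy can be lost only at $p$. Suppose that a sequence $A_i$ loses energy $\ell/bm$ there, with $\ell$ a positive integer. Then $\ell/bm\le\kappa_m$, so
\begin{equation}\label{eq:ell}
0<b\ell\le c^2.
\end{equation}

Work in the chart about $p$. The limit extends over a small ball on a $\Gamma$-equivariant bundle $E'$, with weights $\pm c'$ at the origin for some integer $c'$. The gauge transformations which give convergence on the boundary sphere are equivariant isomorphisms between $E$ and $E'$ there. Use one of them to glue $E$ and $E'$ to an equivariant bundle over $S^4$. This has weights $\pm c$ and $\pm c'$ at the two poles. For large $i$, the Chern--Weil formula shows that its second Chern number is $\ell$.

Now $H^4_\Gamma(S^4)=H^4(B\Gamma)\oplus\Z\tau$, where $\tau$ is the Thom class of $\C^2$. Let $u$ be the standard generator of $H^2(B\Gamma)$, so that $u^2$ generates $H^4(B\Gamma)=\Z/bm$. The class $\tau$ restricts to zero at one pole and to the Euler class $\pm bu^2$ at the other. The equivariant second Chern class restricts to $-c^2u^2$ and $-c'^2u^2$ at the poles, and its $\tau$-coefficient is $\ell$. Hence
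\[
t:=c^2\pm b\ell\equiv c'^2\pmod{bm}
\]
for one choice of sign. By \eqref{eq:ell}, we have $0\le t\le2c^2$.

We claim that $t$ is a perfect square. If $t>0$, then $t^2$ divides $m$, so $t\equiv c'^2\pmod{t^2}$. Every prime dividing $t$ therefore divides $t$ and $c'^2$ to the same order, which is even. This proves the claim.

Write $t=s^2$. Then $0\le s<2c$ and $s\neq c$. Since $s^2\equiv c^2\pmod b$ and $b$ is prime, $b$ divides $s-c$ or $s+c$. Both numbers are nonzero and have absolute value less than $3c<b$. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:compact}
Let $m$ be good. If every instanton in $\cM$ has energy less than $\delta(P_i)$ on each end $P_i$, then $\cM$ is compact.
\end{lemma}
\begin{proof}
By (G2) and Lemma~\ref{lem:bubble}, any sequence has a subsequence converging up to gauge on all compact sets. Since $\kappa_m<\delta(\theta)$, (G1) applies on every end, and the convergence holds in the weighted norm. The gauge transformations used tend to the compact group $U(1)$ on the end $\cY$. A further subsequence therefore converges in $\cB$.
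\end{proof}

\subsection{Reducible instantons}
The stabilizer of $\theta$ acts on $\cB$, and $-1$ acts trivially. This gives an action of the circle $U(1)/\{\pm1\}$ for which $F^+$ is equivariant. The stabilizer of a connection is the centralizer of its holonomy and embeds in $U(1)$, so it is either $\{\pm1\}$ or $U(1)$. The circle therefore acts freely away from its fixed points. These are the split connections on $L\oplus L^{-1}$, where $L$ is asymptotic to $\cL^c$ on the end $\cY$.

\begin{lemma}\label{lem:fixed}
The circle has a finite, nonzero number of fixed points in $\cM$. At each of them, $L=\cL^c\otimes N$ for a line bundle $N$ which is trivial outside $W$ and has torsion first Chern class.
\end{lemma}
\begin{proof}
Consider a fixed point in $\cM$. The isotropy weight of $L$ along the connected set $\Delta\setminus p$ is $c$ modulo $b$. Its weight at $p$ is $\pm c$ modulo $bm$. As $2c\not\equiv0\pmod b$, this weight is $c$. Thus $N=L\otimes\cL^{-c}$ descends to the underlying space of $Z$. By \eqref{eq:x},
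\[
c_1(L)=(c+jbm)x+e
\]
for some $j\in\Z$ and $e\in H^2(W;\Z)$. The energy is $(c+jbm)^2/(b^2m)-e^2$. Since $bm>2c$ and $W$ is negative-definite, this equals $\kappa_m$ only if $j=0$ and $e$ is torsion.

There are finitely many such $N$. Because $b_1(Z)=b^+(Z)=0$, Hodge theory gives each $L$ exactly one anti-self-dual connection up to gauge. The choice $e=0$ gives a point of $\cM$.
\end{proof}

At a fixed point, the linearization of $F^+$ is a sum of two operators. The first acts on untwisted real forms and is invertible, again because $b_1=b^+=0$. The second is the complex operator of (G3) with $\Lambda=L^2$, and the circle acts on its domain and target with weight one. We compute its index by comparison with $\oP$, the orbifold $\PP$ with reversed orientation.

\begin{lemma}\label{lem:model}
Give $\PP$ a K\"ahler metric and $\cO(a)$ its connection with harmonic curvature. For any $b\geq 2$, $m\ge1$ and $0<a<b$, the complex in \textup{(G3)} for $\cO(a)$ over $\oP$ is acyclic.
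\end{lemma}
\begin{proof}
The self-dual forms of $\oP$ are the primitive $(1,1)$-forms of $\PP$. The K\"ahler identities identify $d^*\oplus d^+$ with
\[
\bar\partial+\bar\partial^*\colon\Omega^{1,0}(\cO(a))\oplus\Omega^{1,2}(\cO(a))\longrightarrow\Omega^{1,1}(\cO(a)).
\]
It suffices to show that the sheaf $\Omega^1_{\PP}(a)$ has no cohomology. Consider the Euler sequence
\[
0\to\Omega^1_\PP(a)\to\cO(a-1)\oplus\cO(a-b)\oplus\cO(a-bm)\to\cO(a)\to0.
\]
For $d>-(1+b+bm)$, the sheaf $\cO(d)$ has no higher cohomology, and its sections are the polynomials of weighted degree $d$. The map on sections is thus multiplication by $z_0$ from $\C z_0^{a-1}$ to $\C z_0^a$. This is an isomorphism.
\end{proof}

\begin{lemma}\label{lem:index}
At each fixed point in $\cM$, the complex operator has index $n$.
\end{lemma}
\begin{proof}
We may compute the index using a connection on $L^2$ that is flat over $W$. By (G3), $\ind(W)=-1$ and $\ind(Z)=\ind(V)$. Here and below, the line bundle on $V$ is $\cL^{2c}$.

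Choose simply connected manifolds $X$ and $X_0$ bounded by $Y_m$ and $Y$. Push a genus $g$ Seifert surface $F$ for $K$ into $X_0$, and let $\cX_0$ be the orbifold with isotropy $\Z/b$ along $F$. Form the closed orbifold
\[
\widehat Z=X\cup V\cup-\cX_0.
\]
Extend $\cL$ as the line bundle associated to $\Delta\cup F$. Then $\cL^{2c}$ is trivial on $X$, and on $\cX_0$ it is flat with meridional holonomy $\omega^{\pm1}$. By Section~\ref{sec:signatures}, the complex on $-\cX_0$ has $h^0=h^1=0$ and $h^2=g+n+b^-(X_0)$. Therefore
\begin{equation}\label{eq:closed}
\ind(\widehat Z)=\ind(V)-b^+(X)-\bigl(g+n+b^-(X_0)\bigr).
\end{equation}

By Kawasaki's index theorem \cite{Kaw}, $\ind(\widehat Z)$ is a sum of characteristic numbers of the strata. For our line bundle, it depends only on the Euler characteristic and signature of the underlying space, the genus and self-intersection of $\Delta\cup F$, and the local model at $p$.

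Repeat the construction for the unknot in $S^3$, writing $V_U$ for its orbifold trace. Use a Seifert surface of genus $g$, and replace $X$ and $X_0$ by punctured connected sums of copies of $\pm\mathbb{CP}^2$ with the same $b^\pm$. All the data just listed are unchanged, while $n$ is replaced by zero. Equation \eqref{eq:closed} gives $\ind(V)=\ind(V_U)+n$.

Finally, apply \eqref{eq:closed} to the unknot with $g=0$ and $X=X_0=B^4$. In this case $\widehat Z=\oP$, so $\ind(V_U)=0$ by Lemma~\ref{lem:model} with $a=2c$.
\end{proof}

\subsection{Orientations}
At a fixed point in $\cB$, the splitting of the linearized operator orients its determinant line. We call this the \emph{complex orientation}. It varies continuously along the fixed set.

We use the following result of Donaldson \cite[Section 3]{Don87}. On a closed oriented $4$-manifold, the determinant line over the space of $SU(2)$-connections modulo gauge is trivial. Moreover, if $N$ is a line bundle with torsion first Chern class, the complex orientations at $N\oplus N^{-1}$ and at the product connection give the same trivialization, when defined using the same homology orientation.

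\begin{lemma}\label{lem:orient}
The determinant line over $\cB$ has a trivialization that agrees with the complex orientation at every fixed point in $\cM$.
\end{lemma}
\begin{proof}
We first show that every element of $\cG$ is homotopic to one supported in $W$. On the ends this is immediate, as $SU(2)$ is connected. The orbifold $V$ deformation retracts onto $\cY\cup\Delta$. Along $\Delta$ the isotropy has distinct eigenvalues on $E$, so a gauge transformation is diagonal there. It thus gives a map $(\Delta,\partial\Delta)\to(U(1),1)$. This map is null-homotopic relative to the boundary, which proves the claim.

Since $\pi_1(\cB)=\pi_0(\cG)$, every loop in $\cB$ is represented by a path of connections that agree with $A_0$ outside $W$. Similarly, by Lemma~\ref{lem:fixed}, a fixed point in $\cM$ can be joined within the fixed set to a split connection that agrees with $A_0$ outside $W$ and is a flat connection $N\oplus N^{-1}$ on $W$. Join this in turn to $A_0$ by a linear path.

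All connections in these paths extend by the product connection over the double of $W$. Excision identifies the determinant lines along the paths with those for the double, up to a constant factor. At split connections this identification respects the real and complex summands, and so it respects complex orientations. The lemma now follows from Donaldson's result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Suppose that the conclusion fails. Then $\cM$ is compact by Lemma~\ref{lem:compact}. We perturb $F^+$ equivariantly in a neighborhood of $\cM$. As Fredholm maps are locally proper, we can keep the zero set compact.

At each fixed point in $\cM$, the complex operator has positive index. It can therefore be made surjective by adding a small complex-linear map of finite rank. Add this map in a slice chart, multiplied by an invariant cutoff function. The section is unchanged on the fixed set, and is now transverse near each fixed zero. The circle acts freely on the rest of the zero set. There we achieve transversality by adding a generic small combination of finitely many equivariant sections, supported away from the fixed set.

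By Lemmas~\ref{lem:fixed}, \ref{lem:index} and \ref{lem:orient}, the resulting zero set is a closed oriented $2n$-manifold. The circle acts freely on it away from $r\geq1$ fixed points. Each of these has a neighborhood modelled on $\C^n$, with the scalar action and the complex orientation. Remove these neighborhoods and divide by the circle. We obtain a compact oriented manifold whose boundary consists of $r$ copies of $\mathbb{CP}^{n-1}$, all oriented alike. It carries a circle bundle that restricts to the Hopf bundle on each copy. The $(n-1)$st power of the Euler class of this bundle evaluates to $\pm r$ on the boundary. It must also evaluate to zero, a contradiction.
\end{proof}

\section{Linear Independence}\label{sec:independent}

A linear relation in $\Theta^3_\Q$ among integer homology spheres gives a connected manifold $Q$ with $b_1(Q)=b_2(Q)=0$ whose boundary is the corresponding disjoint union. One obtains $Q$ from the rational homology ball by attaching $3$-handles along the connected sum spheres. We apply Theorem~\ref{thm:general} to manifolds built from $Q$. The first argument below is that of Furuta \cite{Fur}. The second is a finite version of the periodic-end argument of Taubes \cite{Tau}.

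\begin{proof}[Proof of Theorem~\ref{thm:independent}]
After reversing the orientation of $Y$ if necessary, we may assume that $\sigma_K$ takes a negative value.

For the first assertion, fix metrics on all the $Y_m$. Choose good integers $m_1<m_2<\cdots$ inductively so that $\kappa_{m_i}$ is less than $\delta(Y)$ and less than $\delta(\pm Y_{m_j})$ for all $j<i$. Suppose there is a nontrivial relation among the $Y_{m_i}$. Let $m_i$ be the largest index that occurs; we may assume that its coefficient is positive. Attach the cobordism $B_{m_i}\cup\dots\cup B_1$ to all but one of the copies of $Y_{m_i}$ in $\partial Q$. The result is a manifold $W$ as in Theorem~\ref{thm:general}, in which every $P_l$ is $Y$ or $\pm Y_{m_j}$ with $j<i$. The total energy $\kappa_{m_i}$ is less than every $\delta(P_l)$, which contradicts that theorem.

For the second assertion, let $Y=S^3$ and let $m_0$ be good. Suppose there is a nontrivial relation among the $Y_m$ with $m\ge m_0$. Let $s$ be the largest index that occurs, again with positive coefficient. Keep one copy of $Y_s$ in $\partial Q$, and cap every other positively oriented component $Y_j$ with $B_j\cup\dots\cup B_1\cup B^4$. Each negatively oriented component is $-Y_j$ for some $j<s$; to it, attach $B_s\cup\dots\cup B_{j+1}$.

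We obtain a negative-definite cobordism $U$ with $b_1=0$ from $k$ copies of $Y_s$ to a single copy of $Y_s$. Each incoming boundary component is adjacent to a copy of the simply connected cobordism $B_s$. By Theorem~\ref{thm:definite}, $k\ge1$.

Fix a metric on $B_s$ that is a product near the boundary. Let $T\subset B_s$ be an interior parallel copy of the incoming boundary, and choose $0<\varepsilon<\min\{\delta(-Y_s),1/2\}$. There is an $\eta>0$ such that for any instanton on $B_s$ of energy less than $\eta$, the Chern--Simons invariant of its restriction to $T$ lies within $\varepsilon$ of an integer. Indeed, by (G2), a sequence with energy tending to zero subconverges in the interior to a flat connection, and this is trivial since $\pi_1(B_s)=1$.

Choose $d>\kappa_{m_0}/\eta$. Glue copies of $U$ in a rooted tree with $d$ levels, attaching a new copy to each incoming boundary component of the previous level. Attach $B_s\cup\dots\cup B_{m_0+1}$ to the outgoing boundary of the root. This gives a manifold $W$ as in Theorem~\ref{thm:general}, with $m=m_0$ and every $P_i$ equal to $-Y_s$. Use the fixed metric on the copies of $B_s$ adjacent to the incoming boundary of each copy of $U$.

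Let $A\in\cM$, and consider an end $P_i$. The path from this end to the root crosses $d$ disjoint copies of $B_s$ with the fixed metric. On one of them $A$ has energy less than $\eta$. The copy of $T$ in it separates $Z$; let $O$ be the side containing $P_i$. Then $O$ is a manifold, and $A$ is asymptotically trivial on all its ends. The energy of $A$ on $O$ is thus congruent modulo $\Z$, up to sign, to the Chern--Simons invariant on $T$. It also lies between $0$ and $\kappa_{m_0}<1/2$, so it is less than $\varepsilon$. Hence $A$ has energy less than $\delta(P_i)$ on the end $P_i$. Since $A$ and $i$ were arbitrary, this contradicts Theorem~\ref{thm:general}.
\end{proof}

\section{Ribbon Disks}\label{sec:disks}

We now take $Y=S^3$ and $b=4$, and replace $\theta$ by an irreducible flat connection. Given a slice disk $D$, let $\cX_D$ be the orbifold $B^4$ with isotropy $\Z/4$ along $D$. Traceless representations of $\pi_1(X_D)$ define flat connections on $\cX_D$.

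\begin{lemma}\label{lem:sum}
There is a diffeomorphism $C_{D,m}\cup V\cong\cX_D\#\oP$ that is the identity on $\cY$. The connected sum is taken at an interior point of $D$ and at $q\in S$.
\end{lemma}
\begin{proof}
The orbifold locus of the connected sum is the disk $D\#S$. By the construction in Section~\ref{sec:trace}, a regular neighborhood of the union of this disk with $\cY$ is $V$. Its complement is the union of $X_D$ and the smooth $4$-ball in $\oP$ complementary to $S$. These meet in the exterior of the unknot in the connected sum sphere. This solid torus is a neighborhood of a meridian of $D$ in $\partial X_D$, and it is unknotted in the boundary of the ball. The ball is thus a $2$-handle attached along a meridian. Its framing is $-m$, because the resulting filling slope is $1/m$.
\end{proof}

\begin{lemma}\label{lem:ribbon}
Let $D$ be ribbon, and let $\rho$ be an irreducible, nondegenerate, traceless representation that extends over $X_D$. Then the extension is unique. The cohomology $H^*(\cX_D;\ad\rho)$ is one-dimensional and lies in degree two, and its intersection form is nonzero.
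\end{lemma}
\begin{proof}
Since $D$ is ribbon, the knot group surjects onto $\pi_1(X_D)$. This gives uniqueness, and shows that $H^1(\cX_D;\ad\rho)$ injects into $H^1(\cY;\ad\rho)=0$. Irreducibility gives $H^0=0$ for both orbifolds. By duality, $\cY$ is acyclic, the groups $H^3$ and $H^4$ of $\cX_D$ vanish, and the form on $H^2$ is nondegenerate.

The spaces $X_D$ and $D\times S^1$ have Euler characteristic zero. The twisted Euler characteristic of $\cX_D$ therefore equals that of the orbifold neighborhood of $D$. This is the dimension of the subspace of $\mathfrak{su}(2)$ fixed by $\rho(\mu)$, which is one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:disks}]
The two manifolds are homeomorphic relative to the boundary by \cite{Fre}. Reversing orientation changes the sign of $m$ and of the form in Lemma~\ref{lem:ribbon}. We may thus assume that the form is negative, and prove the claim for large positive $m$. The flat connection $A_\rho$ on $\cX_D$ is then an irreducible regular instanton of index zero. Let $m$ be large enough that
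\[
\kappa=\frac1{16m}<\delta(\rho).
\]

We first describe the relevant instantons on $\oP$. The integral orbifold cohomology $H^4(\PP)=H^4_{S^1}(S^5)$ is infinite cyclic, generated by the square of $x=c_1(\cO(1))$. Suppose that an instanton lives on a bundle with weights $\pm1$ at $p$ and $c_2=-tx^2$. Its energy is $t/16m$, so $t\ge0$. Restricting $c_2$ to $p$ shows that $t\equiv1\pmod{4m}$. Hence
\begin{equation}\label{eq:min}
\text{an instanton on $\oP$ with weights $\pm1$ at $p$ has energy at least $\kappa$.}
\end{equation}

When equality holds, the only reducible instanton is the one on $\cO(1)\oplus\cO(-1)$, which we call $A_\PP$. By Lemma~\ref{lem:model} with $a=2$, its deformation complex has $H^0=\R$ and $H^1=H^2=0$. This remains true for metrics close to the K\"ahler one. The moduli space of energy $\kappa$ has formal dimension $-1$. Since $\PP$ is simply connected as an orbifold, for a generic such metric it contains no irreducible instantons \cite[Section 4.3]{DK}. We fix a metric of this kind.

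Let $Z=C_{D,m}\cup V$. By Lemma~\ref{lem:sum}, we can graft $A_\rho$ and $A_\PP$ to a connection on $Z$. Consider the moduli space $\cM_\rho$ of instantons in the configuration space of this connection. They are asymptotic to $\rho$, hence irreducible. They have energy $\kappa$ and weights $\pm1$ at $p$. The formal dimension is $0+(-1)+1=0$, the last term being the dimension of the stabilizer on the neck.

Any bubble costs at least $1/4m>\kappa$, and $\kappa<\delta(\rho)$. By (G1) and (G2), $\cM_\rho$ is compact. The same holds for the parametrized moduli space over any path of metrics that is constant on the end. The Fredholm section defining $\cM_\rho$ therefore has a count of zeros modulo two which does not depend on the metric.

Stretch the neck of $\cX_D\#\oP$. Any sequence of instantons with neck length tending to infinity subconverges, without bubbling, to instantons on the two summands. The one on $\oP$ has weights $\pm1$ at $p$, so by \eqref{eq:min} it carries all of the energy. It is therefore $A_\PP$. The instanton on $\cX_D$ is flat, and it is asymptotic to $\rho$ by (G1), so it is $A_\rho$. Both are unobstructed, and the gluing theorem applies \cite[Section 7.2]{DK}. The gluing parameter lies in the centralizer $U(1)$ of the isotropy at $q$, and the stabilizer of $A_\PP$ acts transitively on this group. For a long neck, $\cM_\rho$ is thus a single regular point, and the count is one.

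Now suppose that $C_{D,m}$ and $C_{D',m}$ are diffeomorphic relative to the boundary. Then also $Z\cong\cX_{D'}\#\oP$ by a diffeomorphism that is the identity on $V$. Stretch this second neck. If $\cM_\rho$ were nonempty for arbitrarily long necks, the same argument would produce a flat connection on $\cX_{D'}$ asymptotic to $\rho$. By hypothesis there is none. The count is therefore zero, a contradiction.
\end{proof}

\section{Examples and further discussion}\label{sec:examples}

\subsection{Surgeries and doubles}
We first deduce the corollaries concerning signatures.

\begin{proof}[Proof of Corollary~\ref{cor:converse}]
For (1), apply Theorem~\ref{thm:definite} to $K$ and its mirror. This gives $\sigma_K\ge0$ and $\sigma_K\le0$. For (2), Owens--Strle \cite{OS} show that if $S^3_r(K)$ bounds a negative-definite manifold with $r>0$, then so does $S^3_{r'}(K)$ for every rational $r'>r$. The hypothesis thus implies that every positive $1/m$-surgery bounds one, and Theorem~\ref{thm:definite} applies.
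\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:doubles}]
The knot $\Wh_j(K)$ bounds a plumbing of two annuli. One is tied into $K$ with framing $0$, and the other is unknotted with framing $-j$. By \cite{AK}, its branched double cover is obtained by $0$-surgery on $K\#K^r$ and $(-2j)$-surgery on a meridian, where $K^r$ is the reverse of $K$. Hence
\[
\Sigma(\Wh_j(K))=S^3_{1/(2j)}(K\#K^r).
\]
The knot $K\#K^r$ has signature function $2\sigma_K$. Taking branched double covers defines a homomorphism from the concordance group to $\Theta^3_\Q$, so the claim follows from Theorem~\ref{thm:independent}.
\end{proof}

Our hypotheses depend only on the algebraic concordance class. For example, let
\[
K=T_{2,3}\#-\Wh_1(T_{2,3}).
\]
By \cite{HKL}, the knot Floer complexes of $T_{2,3}$ and its Whitehead double agree up to an acyclic summand. Every surgery on $K$ therefore has the same $d$-invariants as the corresponding surgery on the unknot \cite{NW}. The invariant $\widetilde s$ of \cite{DISST} also vanishes on $K$, as both knots are strongly quasipositive of genus one. Nevertheless $\sigma_K(-1)=-2$, so the $1/m$-surgeries on $K$ are linearly independent for large $m$.

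It is also useful to have the whole signature function available. The knot $K=T_{2,3}\#T_{2,3}\#-T_{2,5}$ has $\sigma_K(-1)=0$. However, $\sigma_K(e^{it})$ equals $2$ for $\pi/5<t<\pi/3$ and equals $-2$ for $\pi/3<t<3\pi/5$. Theorem~\ref{thm:independent} applies to both $K$ and its mirror. Thus all but finitely many of the $S^3_{1/m}(K)$, $m\in\Z$, have infinite order in $\Theta^3_\Q$, and the same holds for every knot topologically concordant to $K$.

The sign in Theorem~\ref{thm:definite} cannot be ignored. Every positive surgery on the left-handed trefoil bounds a negative-definite manifold \cite{OS}.

\subsection{Corks}
We now specialize Theorem~\ref{thm:disks} to dihedral representations.

\begin{proof}[Proof of Corollary~\ref{cor:cork}]
The covering involution acts by $-1$ on $H_1(\Sigma(D))$. An extension of $\chi$ therefore defines a representation
\[
\pi_1(X_D)\longrightarrow H_1(\Sigma(D))\rtimes\Z/2\longrightarrow O(2)\subset SO(3)
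\]
sending $\mu$ to a rotation by $\pi$. It lifts to $SU(2)$ because $H^2(X_D;\Z/2)=0$. Let $\rho$ be the restriction of a lift to the knot group. Then $\rho$ is traceless. It is irreducible because $\chi$ is nontrivial of odd order. By transfer, $H^1(\cY;\ad\rho)$ is a summand of $H^1(\Sigma(K);\R\oplus\C_\chi)=0$, so $\rho$ is nondegenerate.

Suppose that $\rho$ extended over $X_{D'}$. Since $D'$ is ribbon, the extension would have the same image as $\rho$. Its projection to $O(2)$ would kill $\mu^2$, and would restrict to an extension of $\chi$ over $\Sigma(D')$. There is no such extension, so Theorem~\ref{thm:disks} applies.

Finally, if $D'=\phi(D)$, then $\phi$ induces a diffeomorphism $C_{D,m}\to C_{D',m}$. If its restriction to the boundary also extended over $C_{D,m}$, the two manifolds would be diffeomorphic relative to the boundary.
\end{proof}

As an illustration, let $\ell$ be an odd prime and let $K$ be the ribbon pretzel knot $P(\ell,-\ell,\ell)$. Let $\phi$ be the rotation exchanging the two outer columns, and let $D$ be any ribbon disk for $K$. The manifold $\Sigma(K)$ is Seifert fibered over $S^2(\ell,\ell,\ell)$. Its characters are trivial on the regular fiber, and correspond to triples $(a_1,a_2,a_3)\in(\Z/\ell)^3$ with sum zero. Up to sign, the linking form is
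\[
\frac{a_1^2-a_2^2+a_3^2}{\ell}=-\frac{2a_1a_3}{\ell}\pmod 1.
\]
The characters extending over $\Sigma(D)$ form an isotropic subgroup of order $\ell$ \cite{CG}. This must be one of $\{a_1=0\}$ and $\{a_3=0\}$, and $\phi$ exchanges the two. A nontrivial $\chi$ in either subgroup is trivial at exactly one cone point. An Euler characteristic count on the base orbifold then gives $H^1(\Sigma(K);\C_\chi)=0$. By Corollary~\ref{cor:cork}, $(C_{D,m},\phi)$ is a cork for all large $|m|$ of one sign. For $\ell=3$ the knot is $9_{46}$ up to mirroring, whose surgeries were studied by Floer-theoretic methods in \cite{DHM}.

\begin{remark}\label{rem:gompf}
Theorem~\ref{thm:disks} does not apply to the standard ribbon disk of $K\#-K$ used by Gompf. An irreducible representation that extends over this disk is irreducible on both summands. It can be deformed by conjugating one summand by the centralizer of the meridian, and is therefore degenerate. The swallow-follow twist preserves each of the resulting circles of representations, so it does not change the component of the character variety in which such a representation lies.
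\end{remark}

\end{document}
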